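# The Auslander conjecture for reductive isotropy and in dimension seven

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

All algebraic groups are real and linear. Let $X=G/H$, where the algebraic subgroup $H$ contains a maximal reductive subgroup of $G$. Call $\Gamma\subset G$ *crystallographic* if it acts properly discontinuously and cocompactly on $X$. Tomanov [To, Conjecture 2] conjectured that every such $\Gamma$ is virtually solvable. For $G=\mathrm{Aff}(\mathbb R^n)$ and $X=\mathbb R^n$ this is Auslander's conjecture.

The best previous results known to me are the following.

- Tomanov's conjecture holds if all simple factors of the Levi subgroup have real rank at most one (Tomanov [To, Theorem 1.2], and independently Dekimpe–Petrosyan [DP]). This extends affine results of Fried–Goldman, Goldman–Kamishima, Grunewald–Margulis, Tomanov and Soifer.
- It holds for $\dim X\le3$, and for NIL-affine actions in dimension at most six [DP]. Dimension four is announced in [To].
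- Auslander's conjecture holds for $n\le3$ (Fried–Goldman), for $n\le5$ [To], and for $n\le6$ (Abels–Margulis–Soifer [AMS4], where dimension seven is left open).
- It holds for linear part in $\mathrm O(n-2,2)$. The linear part cannot be Zariski dense in $\mathrm{SO}(p,q)$ with $|p-q|\ge2$ and $pq>0$, or in $\mathrm{SO}(k+1,k)$ with $k\ge2$ even [AMS2, AMS3].

We prove two theorems. The first has no restriction on rank or dimension.

**Theorem A.** *Let $\Gamma$ be crystallographic on $X$. If the point stabilizers in the Zariski closure of $\Gamma$ are reductive, then $\Gamma$ is virtually solvable. In particular, in every dimension, an affine crystallographic group with completely reducible linear part is virtually solvable.*

This excludes, for example, linear part Zariski dense in $\mathrm{SO}(k+1,k)$ for every odd $k$, although non-cocompact proper actions exist in that case [AMS2]. It also excludes $G_2\subset\mathrm{SO}(4,3)$.

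**Theorem B.** *Auslander's conjecture holds for $n\le7$.*

The proof of Theorem B uses Theorem A and the rank-one theorem, but not [AMS4]. I do not settle the conjectures for arbitrary non-reductive isotropy.

Theorem A is proved by counting. Properness bounds the number of elements with a given Cartan projection. Cocompactness provides elements whose translates of a fixed compact set cover a large ball. We form words in these elements, show that a word can nearly be recovered from its value, and so violate the bound. The use of generic products follows Abels–Margulis–Soifer [AMS1] and Quint [Q].

## 2. Reduction

Pass to a subgroup of finite index so that the Zariski closure of $\Gamma$ is Zariski connected. Call this closure $G$, and let $R(G)$ be its radical. We use the following facts [To, Propositions 2.1 and 2.3, and the proof of 2.4].

1. The unipotent radical of $G$ is transitive on $X$. Thus again $X=G/H$, with $H$ containing a maximal reductive subgroup.
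2. Let $\Delta=\Gamma\cap R(G)$, and let $J$ be the unipotent radical of its Zariski closure. Then $\Gamma/\Delta$ is crystallographic on $X'=J\backslash X=G/JH$.
3. If $\Delta$ is trivial, the image of $\Gamma$ in $G/R(G)$ is discrete.

Let $G'$ be the algebraic quotient of $G$ by the kernel of its action on $X'$. Let $\Gamma'$ be a torsion-free subgroup of finite index in $\Gamma/\Delta$; it embeds in $G'$. Being Zariski dense in a semisimple group, $\Gamma'$ has no nontrivial solvable normal subgroup. By (3) it embeds discretely in $G'/R(G')$. We call $(\Gamma',G',X')$ the *reduced action*. If $\Gamma$ is not virtually solvable, then $\Gamma'$ is infinite.

If $H$ is reductive, the unipotent radical of $G'$ acts simply transitively on $X'$. For an affine group with completely reducible linear part, the unipotent radical of $G$ consists of translations, so $H$ is reductive. Theorem A therefore follows from part (a) of the next theorem. Part (b) is needed for Theorem B.

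**Theorem C.** *Let $U\neq1$ be a simply connected nilpotent Lie group, and let $S$ be the identity component of a reductive algebraic subgroup of $\mathrm{Aut}(U)$. Let $\Gamma\subset U\rtimes S$, with projection $\ell:\Gamma\to S$. Assume that $\ell(\Gamma)$ is Zariski dense and that $\Gamma\to\mathrm{Ad}(S)$ has finite kernel and discrete image. Then neither of the following holds.*

*(a) $\Gamma$ acts properly discontinuously and cocompactly on $U$.*

*(b) $U$ is a vector space, and $\Gamma$ acts properly discontinuously and cocompactly on $U\times\mathbb R$ by $\gamma(x,z)=(\gamma x,z+\tau_\gamma(x))$, with $\tau_\gamma$ affine.*

## 3. Proof of Theorem C

Assume (a) or (b). The letter $C$ denotes constants that depend only on the action and on the fixed choices in §§3.1–3.3.

### 3.1. Boxes

Write $S=KAN=K\exp(\mathfrak a^+)K$, where $\mathfrak a$ includes the split centre and $N$ corresponds to the positive roots. Let $\mu(\gamma)\in\mathfrak a^+$ be the Cartan projection of $\ell(\gamma)$.

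Identify $U$ with its Lie algebra. Choose $S$-invariant subspaces $\mathfrak u_1,\dots,\mathfrak u_s$ such that $\bigoplus_{i\ge j}\mathfrak u_i$ is the $j$th term of the lower central series. Choose a basis $e_1,\dots,e_n$ with $e_i\in\mathfrak u_{s_i}$ of $\mathfrak a$-weight $\chi_i$. Let $\Phi$ be the set of weights, and put
$$|x|=\max_i|x_i|^{1/s_i},\qquad B_T=\{|x|\le T\},\qquad D=\sum_i s_i .$$
Haar measure is Lebesgue measure, so $\operatorname{vol}B_T=2^nT^D$. Elements of a compact subset of $S$ distort $|\cdot|$ by a bounded factor.

Call $\Psi\subset\Phi$ *closed* if $(\Psi+\Psi)\cap\Phi\subset\Psi$. Its weight spaces then span a subgroup $U^\Psi$. By the Baker–Campbell–Hausdorff formula, $(xy)_i-x_i-y_i$ is a polynomial of weighted degree at most $s_i$ in coordinates of lower degree. This gives two facts that we use throughout.

- We have $|xy|\le C(1+|x|+|y|)$.
- If a closed set $\Psi$ is the disjoint union of closed sets $\Psi'$ and $\Psi''$, then multiplication $U^{\Psi'}\times U^{\Psi''}\to U^\Psi$ is a measure-preserving bijection. The two factors of $x$ have size at most $C(1+|x|)$.

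### 3.2. Covering a large box

**Lemma 1.** *There are a box $B=B_h$, $h\ge1$, and a nondecreasing function $\kappa$ with the following property. For each $T\ge h$ there is a finitely supported function $\omega_T:\Gamma\to[0,1]$, supported on elements with $\gamma B\cap B_T\ne\emptyset$, such that*
$$\sum_\gamma\omega_T(\gamma)1_{\gamma B}\ge1\ \text{ on }B_T,\qquad \sum_\gamma\omega_T(\gamma)1_{\gamma B_r}\le\kappa(r)\ \text{ on }B_{T^2}\quad(r\le T).$$

*Proof.* In case (a), choose $B$ with $\Gamma B=U$, and put $\omega_T(\gamma)=1$ when $\gamma B$ meets $B_T$. The upper bound is properness.

In case (b), choose $h$ so that the translates of $B\times[-h,h]$ cover $U\times\mathbb R$. For large $T'$, put $\omega_T(\gamma)=h/T'$ if $|\tau_\gamma(x)|\le T'+h$ for some $x\in B\cap\gamma^{-1}B_T$, and zero otherwise. Covering $\{y\}\times[-T',T']$ requires at least $T'/h$ translates. This gives the lower bound.

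By properness, for all but finitely many $\gamma$ the function $\tau_\gamma$ has no zero on the convex set $B_{3T^2}\cap\gamma^{-1}B_{3T^2}$. This set contains $2x-x'$ whenever $x,x'\in B_{T^2}\cap\gamma^{-1}B_{T^2}$. For such $\gamma,x,x'$ it follows that $|\tau_\gamma(x')|\le2|\tau_\gamma(x)|$.

So, if $T'$ is large enough, every $\gamma$ in the support satisfies $|\tau_\gamma|\le3T'$ on $B_{T^2}\cap\gamma^{-1}B_{T^2}$. If $y\in B_{T^2}\cap\gamma B_r$, then $\gamma(B_r\times[-1,1])$ contains a segment of length $2$ in $\{y\}\times[-4T',4T']$. The translates of $B_r\times[-1,1]$ have multiplicity bounded in terms of $r$. This gives the upper bound. ∎

Let $p_T$ be the probability measure on $\Gamma$ proportional to $\omega_T(\gamma)\operatorname{vol}(\gamma B\cap B_T)$. The normalizing sum is at least $\operatorname{vol}B_T$.

Push $p_T$ to the compact cube $[-\infty,\infty]^\Phi$ by $\gamma\mapsto(\chi(\mu(\gamma)))_\chi$. Restrict $T$ to a sequence tending to infinity along which these measures converge. The limit gives positive mass to some open face of the cube. Hence there are a partition $\Phi=\Phi^-\sqcup\Phi^0\sqcup\Phi^+$ and constants $\nu_0\ge1$, $c>0$ such that, for every $R>0$, the set
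$$\Gamma_R=\{\gamma:\ \pm\chi(\mu(\gamma))>R\text{ for }\chi\in\Phi^\pm,\quad |\chi(\mu(\gamma))|<\nu_0\text{ for }\chi\in\Phi^0\}$$
satisfies
$$p_T(\Gamma_R)\ge c\quad\text{for all large }T.\tag{1}$$
Each $\Gamma_R$ is infinite, since $p_T(\gamma)\to0$ for fixed $\gamma$.

Letting $R\to\infty$ shows that $\Phi^\pm$ and $\Phi^\pm\cup\Phi^0$ are closed. Denote the corresponding groups by $U^\pm$, $U^{\ge}$ and $U^{\le}$. Since positive roots are nonnegative on $\mathfrak a^+$, the groups $U^+$ and $U^\ge$ are $AN$-invariant.

Put
$$\phi=-\sum_{i:\chi_i\in\Phi^-}\chi_i,\qquad q_T(\gamma)=\prod_{i:\chi_i\notin\Phi^-}\min\bigl(e^{\chi_i(\mu(\gamma))},T^{s_i}\bigr).$$
After a left translation and an element of $K$, the set $\gamma B\cap B_T$ lies in $\exp(\mu(\gamma))B_C\cap B_{CT}$. Its volume is therefore at most $Cq_T(\gamma)e^{-\phi(\mu(\gamma))}$. Thus
$$\omega_T(\gamma)\,q_T(\gamma)\,e^{-\phi(\mu(\gamma))}\ge C^{-1}T^Dp_T(\gamma).\tag{2}$$

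### 3.3. Words

For $\pi\in\Gamma$ define $k(\pi)\in K$ by $\ell(\pi)\in k(\pi)AN$.

**Lemma 2.** *Let $\Gamma_*\subset\Gamma$ be a subset with Zariski dense image in $S$. There are a finite set $F\subset\Gamma_*$ and a compact set $\mathcal C\subset AN$ such that, for all $\gamma,\pi'\in\Gamma$, some $f\in F$ satisfies*
$$k(\gamma f\pi')^{-1}\,\ell(\gamma f)\,k(\pi')\in\exp(\mu(\gamma))\,\mathcal C.\tag{3}$$

*Proof.* Let $M=Z_K(A)$. For each $(k_2,k)\in K^2$, some $f\in\Gamma_*$ puts $k_2\ell(f)k$ in the big cell $N^-MAN$. By compactness finitely many $f$ suffice, and we can arrange $k_2\ell(f)k=n^-mb$ with $n^-\in N^-$ and $b\in AN$ bounded, and $m\in M$.

Apply this to $\ell(\gamma)=k_1ak_2$ and $k=k(\pi')$. The element $(an^-a^{-1})m$ is bounded, so it equals $k_3b'$ with $k_3\in K$ and $b'\in AN$ bounded. Then $\ell(\gamma f)k=k_1k_3\,a\,(a^{-1}b'a)b$, and $a^{-1}b'a$ is bounded. ∎

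Fix such a choice of $f$ for each pair, and write $\gamma*\pi'=\gamma f\pi'$. The *value* of a word $(\gamma_m,\dots,\gamma_1)$ is $\pi_m$, where $\pi_0=1$ and $\pi_j=\gamma_j*\pi_{j-1}$.

By (3), $\ell(\pi_m)=k(\pi_m)\,a_mc_m\cdots a_1c_1$, with $a_j=\exp\mu(\gamma_j)$ and $c_j\in\mathcal C$. Moving all the $a_j$ to the left keeps each conjugated $c_j$ bounded. Hence
$$\Bigl\|\mu(\pi_m)-\sum_j\mu(\gamma_j)\Bigr\|\le Cm.\tag{4}$$

For $v\in\mathfrak a^+$ let $E(v)=\{\gamma:\|\mu(\gamma)-v\|\le1\}$, a finite set. If $\pi=\gamma*\pi'$ with $\gamma\in E(v)$, then $\exp(-v)k(\pi)^{-1}\ell(\gamma)$ is bounded, by (3). By discreteness,
$$\text{for given }\pi\text{ and }v,\text{ at most }C\text{ pairs }(\gamma,\pi')\in E(v)\times\Gamma\text{ satisfy }\pi=\gamma*\pi'.\tag{5}$$

### 3.4. The upper bound from properness

**Lemma 3.** *There is a constant $R_0$ with the following property. Let $\nu\ge1$, and let $E\subset\Gamma_1$ be finite. Suppose that each $\gamma\in E$ satisfies*
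$$|\chi(\mu(\gamma))|\le\nu\ \ (\chi\in\Phi^0),\qquad \chi(\mu(\gamma))\ge R_0\nu\ \ (\chi\in\Phi^+),\qquad \phi(\mu(\gamma))\le\varphi.$$
*Then the words of length $m$ in $E$ have at most $C_Ee^{m(\varphi+C\nu)}$ distinct values, with $C_E$ independent of $m$.*

Here $\Gamma_1$ means $\Gamma_R$ with $R=1$.

*Proof.* Fix a word. The map $h_j=k(\pi_j)^{-1}\pi_j\pi_{j-1}^{-1}k(\pi_{j-1})$ has the form $x\mapsto t_j\cdot a_jc_j(x)$, with $|t_j|\le C_E$. Choose any $x_0\in U^\le\cap B_1$ and $u_m\in U^+\cap B_1$.

Going forwards, define $x_j,x_j'\in U^\le$ and $y_j,z_j\in U^+$ by
$$c_j(x_{j-1})=x_j'y_j,\qquad t_j\,a_j(x_j')=x_jz_j .$$
On $U^\le$ the map $a_j$ multiplies sizes by at most $e^\nu$. So all these elements have size at most $C_Ee^{C_1\nu j}$, with $C_1$ independent of $E$.

Going backwards, define
$$u_{j-1}=c_j^{-1}\bigl(y_j^{-1}\,a_j^{-1}(z_j^{-1}u_j)\bigr)\in U^+ .$$
Then $h_j(x_{j-1}u_{j-1})=x_ju_j$, and
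$$|u_{j-1}|\le C_Ee^{C_1\nu j}+Ce^{-R_0\nu/s}|u_j|.$$
Choose $R_0$ so that $Ce^{(C_1-R_0/s)\nu}\le1/2$ for all $\nu\ge1$. Then $|u_j|\le C_Ee^{C_1\nu j}$ for all $j$.

Let $Z$ be the set of all points $x_0u_0$ obtained in this way. We have shown that $Z\subset B_{C_E}$ and that the points of $\pi_jZ$ have size at most $C_Ee^{C_1\nu j}$. The map $x_0\mapsto x_m$ is the action of $h_m\cdots h_1$ on $U/U^+$. Its Jacobian is $\prod_j\det(a_jc_j\,|\,\mathfrak u/\mathfrak u^+)$. Hence
$$\operatorname{vol}(\pi_mZ)\ge e^{-m(\varphi+C\nu)} .$$

Take one word for each value. In case (a), the sets $\pi_mZ\subset\pi_mB_{C_E}$ have multiplicity bounded independently of $m$. They lie in a box of volume $C_Ee^{C\nu m}$, and the bound follows.

In case (b), summing the cocycle $\tau$ along the word gives $|\tau_{\pi_m}|\le C_Ee^{C\nu m}$ on $Z$. The same argument then applies to the sets $\pi_m(Z\times[0,1])$. ∎

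**Lemma 4.** $\Phi^-\ne\emptyset$.

*Proof.* Suppose not, so that $\phi=0$. Choose distinct elements $\gamma_i\in\Gamma_i$. Along a subsequence, $\alpha(\mu(\gamma_i))\to\infty$ for some simple root $\alpha$. Let $Y$ be the flag manifold of the corresponding maximal parabolic subgroup.

By the Cartan decomposition we may assume that $\gamma_i$ converges to a constant map $\xi\in Y$, locally uniformly on a nonempty Zariski open set $O\subset Y$. We may also assume that $\gamma_i^{-1}\xi$ converges, and we remove its limit from $O$.

Apply Lemma 2 with $\Gamma_*=\{f:f\xi\in O\}$. Choose a compact neighbourhood $Y_0$ of $\xi$ with $FY_0\subset O$. For large $i$ the compact sets $\gamma_iFY_0$ lie in $Y_0\setminus\{\xi\}$, and they converge to $\xi$. Passing to a subsequence, we may assume that they are pairwise disjoint.

For a word in the $\gamma_i$ with value $\pi$, the point $\pi\xi$ now determines the leftmost letter. So at most $|F|^m$ words of length $m$ share a value. Lemma 3 then gives $|E|\le|F|e^{C\nu_0}$ for every finite set $E$ of elements $\gamma_i$ with $i$ large. This is absurd. ∎

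From now on we take $\Gamma_*=\Gamma$. For $v\in\mathfrak a^+$ put
$$\nu(v)=1+\max_{\chi\in\Phi^0}|\chi(v)|,\qquad \delta(v)=\phi(v)-\log|E(v)|,$$
where an empty maximum is $0$. Call $v$ *$R$-deep* if $\pm\chi(v)\ge R\nu(v)$ for all $\chi\in\Phi^\pm$.

By (5), the words of length $m$ in $E(v)$ have at least $(|E(v)|/C)^m$ values. Letting $m\to\infty$ in Lemma 3 gives
$$\delta(v)\ge-C\nu(v)\quad\text{for all sufficiently deep }v.\tag{6}$$

### 3.5. Recovering a letter

Call $\Psi\subset\Phi^-$ *lower* if $\Psi$ and $\Psi^c=\Phi\setminus\Psi$ are closed and $U^{\Psi^c}$ is $AN$-invariant. Both $\emptyset$ and $\Phi^-$ are lower. For a lower set $\Psi$, let $x_\Psi\in U^\Psi$ be the representative of the coset $xU^{\Psi^c}$. Put
$$d_\Psi(v)=\min_{\chi\in\Psi}(-\chi(v)),\qquad D_\Psi=\sum_{i:\chi_i\in\Psi}s_i,\qquad y(\pi)=k(\pi)^{-1}(\pi\cdot1)\in U .$$

Suppose that $\pi=\gamma*\pi'=\gamma f\pi'$, and that $\gamma\beta\in B_r$ for some $\beta\in B$ and $r\ge1$. Put $a=\exp\mu(\gamma)$ and $z=k(\pi)^{-1}(\gamma\beta)$, so that $|z|\le Cr$. By (3) there is a bounded $b\in S$, with $b_0=b\,\ell(f)k(\pi')\in\mathcal C$, such that
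$$k(\pi)^{-1}(\gamma x)=z\cdot ab(\beta^{-1}x)\qquad(x\in U).\tag{7}$$
Take $x=f\pi'\cdot1$ and set $w=b(\beta^{-1}(f\cdot1))\cdot b_0(y(\pi'))$. Since $b_0$ preserves $U^{\Psi^c}$, we get
$$y(\pi)=z\cdot a(w),\qquad |w_\Psi|\le C(1+|y(\pi')_\Psi|)\quad\text{for every lower }\Psi.\tag{8}$$
On $U^\Psi$ the map $a$ multiplies sizes by at most $e^{-d_\Psi(\mu(\gamma))/s}$, provided $d_\Psi(\mu(\gamma))\ge0$. So there is a constant $C_0\ge2s$ such that, whenever $d_\Psi(\mu(\gamma))\ge C_0$,
$$|y(\pi)_\Psi|\le C_0r+e^{-d_\Psi(\mu(\gamma))/(2s)}\,|y(\pi')_\Psi|.\tag{9}$$

Fix a lower set $\Sigma$, and put $\Theta=\Phi^-\setminus\Sigma$. This set is closed. The *shape* of $\gamma$ is $(\lfloor\chi(\mu(\gamma))\rfloor)_{\chi\in\Theta}\in\mathbb Z^\Theta$.

**Lemma 5.** *Let $r_0\ge1$, and let $T$ be large in terms of $r_0$. Fix $\pi\in\Gamma$ and a shape $\sigma$. Consider the elements $\gamma\in\Gamma_1\cap\operatorname{supp}\omega_T$ of shape $\sigma$ such that $\pi=\gamma*\pi'$ for some $\pi'$ with*
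$$|y(\pi')_{\Phi^-}|\le4C_0T,\qquad |y(\pi')_\Sigma|\le4C_0r_0 .$$
*The sum of $\omega_T(\gamma)q_T(\gamma)$ over these elements is at most $C\kappa(Cr_0)T^{D-D_\Sigma}$.*

*Proof.* Take such a $\gamma$, with $z,a,w$ as above. Write $w_{\Phi^-}=w_1w_2$, with $w_1=w_\Sigma$ and $w_2\in U^\Theta$. By (8), $|w_1|\le Cr_0$ and $|w_2|\le CT$. The element $y_-=y(\pi)_{\Phi^-}$ depends only on $\pi$. Since $a$ contracts $U^-$, we have
$$z\,a(w_1w_2)=y_-g,\qquad g\in U^\ge,\quad |g|\le CT.$$
Define
$$Q=\{u\in U^{\Sigma^c}:|u|\le1,\ |a(u)|\le T\},\qquad Z_\gamma=z\,a(w_1Q)=y_-g\,a(w_2^{-1}Q).$$
The set $Z_\gamma$ lies in the fixed coset $y_-U^{\Sigma^c}$. Its volume in this coset is that of $a(Q)$. This is at least $C^{-1}q_T(\gamma)P$, where $P=\prod_{i:\chi_i\in\Theta}e^{\sigma_{\chi_i}}$.

For $u\in Q$ write $w_2^{-1}u=g'w_3$, with $g'\in U^\ge$ and $w_3\in U^\Theta\cap B_{CT}$. The corresponding point of $Z_\gamma$ is $y_-\cdot g\,a(g')\cdot a(w_3)$. Moreover,
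$$g\,a(g')=g\,a(w_2)^{-1}a(u)\,a(w_3)^{-1}$$
has size at most $CT$. Thus all the sets $Z_\gamma$ lie in the single set
$$y_-\cdot(U^\ge\cap B_{CT})\cdot\{x\in U^\Theta:|x_i|\le(CT)^{s_i}e^{\sigma_{\chi_i}}\},$$
whose volume in the coset is at most $CT^{D-D_\Sigma}P$.

Finally, (7) gives $k(\pi)Z_\gamma\subset\gamma B_{Cr_0}\cap B_{CT}$. So $\sum_\gamma\omega_T(\gamma)1_{Z_\gamma}\le\kappa(Cr_0)$ at every point, by Lemma 1. Integrating over the coset proves the lemma. ∎

### 3.6. The contradiction

Call $\Sigma\subset\Phi^-$ *cheap* if it is empty, or if for every $\varepsilon>0$ there is an $\varepsilon^{-1}$-deep $v$ with
$$\delta(v)\le\varepsilon\,d_\Sigma(v).$$
Informally, the weights in $\Sigma$ can be contracted while nearly attaining the bound (6). Let $\Sigma$ be a maximal cheap set. We shall construct a larger one.

**The set $\Sigma$ is lower.** Assume $\Sigma\neq\emptyset$, and let $v_j$ witness cheapness with $\varepsilon=1/j$. Suppose a weight $\chi$ satisfies $\chi(v_j)\le-d_\Sigma(v_j)/2$ for infinitely many $j$. Then $\chi\in\Phi^-$ by deepness, and $\Sigma\cup\{\chi\}$ is cheap. So $\chi\in\Sigma$.

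This applies to a weight that is a sum of two members of $\Sigma$. It applies to at least one of any two weights whose sum is in $\Sigma$. It also applies to $\chi$ if $\chi+\alpha\in\Sigma$ for a positive root $\alpha$. These three statements say that $\Sigma$ is lower.

**Choice of letters.** Fix a small $\varepsilon>0$. The constants $C$ do not depend on it. If $\Sigma\ne\emptyset$, choose $v_0$ witnessing cheapness for $\varepsilon$, and choose $r_0\ge1$ such that $\gamma B$ meets $B_{r_0}$ for all $\gamma\in E(v_0)$. If $\Sigma=\emptyset$, put $r_0=1$.

Next take $R\ge1/\varepsilon$ large, and then $T$ large. Let $\|\sigma\|$ be the maximum norm on $\mathbb Z^\Theta$. The series $\sum_\sigma(1+\|\sigma\|)^{-n-1}$ converges. So by (1) there is a shape $\sigma$ such that the set $E$ of elements of $\Gamma_R\cap\operatorname{supp}\omega_T$ with that shape satisfies
$$p_T(E)\ge C^{-1}(1+\|\sigma\|)^{-n-1}.\tag{10}$$
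Put
$$\lambda=\|\sigma\|+D_\Sigma\log T,\qquad p=\lceil4s\lambda/d_\Sigma(v_0)\rceil .$$
If $\Sigma=\emptyset$, put $p=0$ and omit all terms involving $v_0$ below.

By Lemma 4, $\lambda\to\infty$ as $R,T\to\infty$. Also $1\le\nu(v_0)\le\varepsilon d_\Sigma(v_0)$ and $\delta(v_0)\le\varepsilon d_\Sigma(v_0)$. We can therefore fix $R$ and $T$ so large that
$$1+p\nu(v_0),\quad p\,\delta(v_0),\quad \log\kappa(Cr_0),\quad\log(1+\|\sigma\|)\quad\text{are all at most }C\varepsilon\lambda.\tag{11}$$

**Counting words.** Consider the words made of $m$ blocks. Each block is one letter of $E$ followed, on its right, by $p$ letters of $E(v_0)$. Give such a word the weight $W=\prod\omega_T(\gamma)q_T(\gamma)$, the product being over the first letters of the blocks.

By (9), the value $\pi'$ of any suffix satisfies $|y(\pi')_\Psi|\le2C_0T$ for $\Psi=\Phi^-$ and for $\Psi=\Sigma$. If $\Sigma\ne\emptyset$, the contraction factors in (9) for $\Psi=\Sigma$ and $p$ consecutive letters of $E(v_0)$ have product at most $e^{-\lambda}\le1/T$. Hence the suffix following the first letter of any block satisfies $|y(\pi')_\Sigma|\le4C_0r_0$.

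So we can remove letters from the left, using Lemma 5 for the first letter of each block and (5) for the others. Each letter leaves at most $|F|$ possibilities for the value of the remaining suffix. It follows that the words with any given value have total weight at most
$$\bigl(C^{p+1}\kappa(Cr_0)\,T^{D-D_\Sigma}\bigr)^m .$$
On the other hand, write $\pi$ for the value of a word. Then (2), (4) and (10) give
$$\sum_{\text{words}}W\,e^{-\phi(\mu(\pi))}\ge\bigl(C^{-p-1}\,T^D(1+\|\sigma\|)^{-n-1}e^{-p\delta(v_0)}\bigr)^m .$$
Dividing and using (11), we obtain
$$\sum_{\text{distinct values }\pi}e^{-\phi(\mu(\pi))}\ge\exp\bigl(m(D_\Sigma\log T-C\varepsilon\lambda)\bigr).$$
The vectors $\mu(\pi)$ lie in a ball whose radius is linear in $m$. They are therefore covered by polynomially many unit balls centred at such vectors. For large $m$, some $v=\mu(\pi)$ thus satisfies
$$\delta(v)\le m\,(C\varepsilon\lambda-D_\Sigma\log T).\tag{12}$$

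**Conclusion.** By (4) and (11),
$$\nu(v)\le Cm(1+p\nu(v_0))\le Cm\varepsilon\lambda,\qquad \pm\chi(v)\ge\frac{m(1+p\nu(v_0))}{2\varepsilon}\quad(\chi\in\Phi^\pm).$$
So $v$ is $(C\varepsilon)^{-1}$-deep. Comparing (6) with (12) gives $D_\Sigma\log T\le C\varepsilon\lambda$. For small $\varepsilon$ this forces $\|\sigma\|\ge\lambda/2$.

Hence there is $\chi\in\Theta$ with $\sigma_\chi\le-\lambda/2$. By (4), (11) and the choice of $p$, we have $d_{\Sigma\cup\{\chi\}}(v)\ge m\lambda/4$. Now (12) gives
$$\delta(v)\le C\varepsilon\,d_{\Sigma\cup\{\chi\}}(v).$$
The same $\chi$ occurs for a sequence of $\varepsilon$ tending to $0$. So $\Sigma\cup\{\chi\}$ is cheap, contradicting maximality. This proves Theorems C and A. ∎

## 4. Two obstructions to properness

Let $G=U\rtimes S$, with $U$ unipotent and $S$ reductive, and let $g\mapsto\bar g$ be the projection to $S$. Call an algebraic action on $V=V_1\oplus\dots\oplus V_k$ *triangular* if $S$ acts linearly, preserving each $V_i$, and
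$$(gx)_i=\bar gx_i+P_i(g;x_1,\dots,x_{i-1}),$$
with $P_i$ polynomial in $x$.

Every $G/H$ with $H\supset S$ has this form. Indeed, choose connected $S$-invariant subgroups $U=U_0\supset\dots\supset U_k=U\cap H$, each normal in the preceding one, with $V_i=U_{i-1}/U_i$ abelian and irreducible. Lift $V_i$ to a submodule of $\operatorname{Lie}U_{i-1}$, and use the coordinates $\exp(x_1)\cdots\exp(x_k)H$.

The next lemma adapts the argument of [To, §4.2] and Margulis's opposite-sign argument.

**Lemma 6.** *Let $\Gamma$ be Zariski dense in a Zariski connected group $U\rtimes L$ acting triangularly on $V$, with $L\ne1$ semisimple. Assume:*

*(i) each simple factor of $L$ is $\mathrm{SL}_d(\mathbb R)$, $\mathrm{Sp}_4(\mathbb R)$ or $\mathrm{SO}(3,2)$, and $V$ is the sum of a trivial module and one standard module for each factor;*

*(ii) the zero weight space $V^0$ lies in a single $V_j$.*

*Then $\Gamma$ does not act properly discontinuously.*

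*Proof.* By Benoist [Be], the closed cone of directions of Jordan projections of $\bar\Gamma$ is convex with nonempty interior. It is invariant under the opposition involution $-w_0$, so its interior contains a vector fixed by $-w_0$.

The only nonzero weights of $V$ vanishing on that vector are the middle weights of the factors $\mathrm{SL}_d$ with $d$ odd. A small perturbation makes all of them positive. Hence some $\gamma\in\Gamma$ has a regular Jordan projection $v$ on which no nonzero weight vanishes and for which $V^\ge+w_0V^\ge=V$. Here $V^\ge$ is the sum of the weight spaces with $\chi(v)\ge0$.

After squaring $\gamma$ and conjugating $\Gamma$, we have $\gamma=au=ua$, with $a=\exp(2v)$ and $u\in U$. The element $u$ preserves $V^0$. By (ii) it acts there as a translation by some $e\in V^0$.

Choose $f\in\Gamma$ in the open Bruhat cell: $\bar f=n_1wn_2$, with $n_1,n_2\in N$ and $w$ representing $w_0$. The element $w$ fixes $V^0$ pointwise. For $\mathrm{SO}(3,2)$ this holds because $w$ has determinant $-1$ on each of the two hyperbolic planes. Also $\bar fV_i^\ge+V_i^\ge=V_i$ for all $i$.

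Solving linear equations successively in $V_1,\dots,V_k$, we find a polynomial curve $x(t)$ with $x(t)\in V^\ge$ and $fx(t)\in V^\ge$. We may take $x_i$ constant for $i<j$, and $x_j(t)=x_j(0)+t\,n_2^{-1}e$. Then the $V^0$-components of $x(t)$ and $fx(t)$ both have the form $te+\text{const}$.

It follows that $a^{-m}x(m)$ and $a^{-m}fx(m)$ are exponentially close to points of $V^0$ of the form $me+\text{const}$. Since $(m,x)\mapsto u^{-m}x$ is polynomial, both $\gamma^{-m}x(m)$ and $\gamma^{-m}fx(m)$ converge. The element $\gamma^{-m}f\gamma^m$ maps the first point to the second. These elements are distinct, since $\bar f$ commutes with no nontrivial power of $a$. ∎

The following consequence is essentially contained in [To, §4.2] and [AMS4, Proposition 2.10].

**Corollary 7.** *Suppose that the Zariski closure of $\Gamma\subset\mathrm{Aff}(\mathbb R^n)$ has Levi subgroup $\mathrm{SL}_d(\mathbb R)$, $d\ge2$, or $\mathrm{Sp}_4(\mathbb R)$, acting as the standard module plus a trivial module. Then $\Gamma$ is not properly discontinuous.*

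*Proof.* Pass to a subgroup of finite index and then to a term of the derived series, so that the closure is Zariski connected and perfect. There are invariant linear subspaces $W_0\subset W$ with $W/W_0$ standard. The actions on $W_0$ and on the affine space $\mathbb R^n/W$ have solvable image, and so are trivial. Apply Lemma 6 to an affine subspace parallel to $W$, with $V_1=W/W_0$ and $V_2=W_0$. ∎

**Lemma 8.** *Let $L_1$ be $\mathrm{SL}_3(\mathbb R)$, $\mathrm{SL}_4(\mathbb R)$ or $\mathrm{Sp}_4(\mathbb R)$, with standard module $W_1$. Let $q$ be a form on $\mathbb R^3$ of signature $(3,0)$ or $(2,1)$. Let $\Gamma\subset\mathrm{Aff}(W_1\oplus\mathbb R^3)$ have Zariski closure $G=U\rtimes(L_1\times\mathrm{SO}(q))$, with $U$ unipotent. If the projection $\rho(\Gamma)$ to $\mathrm{SO}(q)$ is a dense subgroup of $L_2=\mathrm{SO}(q)^\circ$, then $\Gamma$ is not properly discontinuous.*

*Proof.* **Step 1: $\rho(\Gamma\cap O)$ is dense for every nonempty Zariski open set $O\subset G$.**

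As the identity neighbourhood $Y\subset L_2$ shrinks, the Zariski closures of $\Gamma\cap\rho^{-1}(Y)$ stabilize, and the limit is a subgroup. Each set $\Gamma\cap\rho^{-1}(Y)$ generates $\Gamma$, since $L_2$ is connected and $\rho(\Gamma)$ is dense. So that subgroup is $G$. Translating by elements of $\Gamma$ gives the claim.

**Step 2: some $\gamma\in\Gamma$ has no eigenvalue of modulus $1$ on $W_1$, while $\rho(\gamma)$ is a nontrivial elliptic element.**

The nontrivial elliptic elements form an open subset of $L_2$. For $L_1=\mathrm{SL}_d$, apply Step 1 to the Zariski open condition that the eigenvalues satisfy $\lambda_i\lambda_j\ne1$ for all $i,j$.

For $L_1=\mathrm{Sp}_4$ it suffices to make $\gamma$ proximal on the irreducible five-dimensional module $W\subset\Lambda^2W_1$. We use the minimal-rank method of Goldsheid and Margulis [GM]. Let $\mathcal S$ be the closure in $\operatorname{End}(W)\times L_2$ of the semigroup of pairs $(t\gamma|_W,\rho(\gamma))$, with $t\in\mathbb R$ and $\gamma\in\Gamma$. Choose $(P,g)\in\mathcal S$ with $P\neq0$ of minimal rank, and put $W'=PW$. We claim that $\dim W'=1$.

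Let $\mathcal T\subset\mathrm{PGL}(W')\times L_2$ be the closure of the semigroup of pairs $([Q|_{W'}],h)$, where $(Q,h)\in\mathcal S$ and $QW=QW'=W'$. The projection $\mathcal T\to L_2$ is proper. Otherwise a normalized sequence $Q_iP$, with bounded second coordinates, would have a nonzero limit of smaller rank.

The Zariski open set $O=\{f\in G:Pf|_{W'}\text{ is invertible}\}$ is nonempty, by irreducibility and minimality of the rank. For $f\in\Gamma\cap O$, the semigroup $\mathcal T$ contains
$$\theta(f)=([Pf|_{W'}],\,g\rho(f)).$$
By Step 1, $\mathcal T\to L_2$ is onto. Its fibre over $1$ is a compact subsemigroup of a group, hence a compact group $K'$. It follows that $\mathcal T$ is a closed subgroup.

By Zariski density, $\theta(f)$ normalizes $\operatorname{Lie}\mathcal T$ for every $f\in O$. So does $\theta(f)^{-1}\theta(fh)=(1,h)$, for $h\in L_2$. Since $\operatorname{Lie}\mathcal T$ surjects onto the perfect algebra $\operatorname{Lie}L_2$, we get $\mathcal T=K'\times L_2$.

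Thus $Pf|_{W'}$ is a scalar multiple of an isometry of a fixed Euclidean structure. By Zariski density this holds for all $f\in L_1$, and hence for all $f$ in the closure of $\mathbb RL_1$ in $\operatorname{End}(W)$. That closure contains rank-one operators, and by irreducibility one of them has $PfP\ne0$. So $\dim W'=1$.

Now write $(P,g)=\lim(t_i\gamma_i|_W,\rho(\gamma_i))$. By Step 1 choose $f\in\Gamma$ with $\operatorname{tr}(fP)\ne0$ and with $\rho(f)g$ nontrivial elliptic. Then $\gamma=f\gamma_i$ works for large $i$.

**Step 3: a bounded orbit.**

Write $l(\cdot)$ for linear parts. Decompose the space as $V^+\oplus V^0\oplus V^-$ according to whether the eigenvalues of $l(\gamma)$ have modulus greater than, equal to, or less than $1$. Then $V^+\neq0$. The $l(G)$-module has the two composition factors $W_1$ and $\mathbb R^3$. So either $V^0$ or $V^+\oplus V^-$ is $l(G)$-invariant, and in both cases $V^0$ is identified with $(\mathbb R^3,q)$.

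Choose the origin so that $\gamma x=l(\gamma)x+e$, with $e$ on the axis of $\rho(\gamma)$. If $e=0$, then $\gamma$ has infinite order and a fixed point, and we are done. Otherwise $q(e)\neq0$ and $q$ is positive definite on $e^\perp$. For a large number $q_0$ put
$$\mathcal K=\{u\in V^0:\ |q(u)-q_0|\le1,\ \ |\langle u,e\rangle|\le1+|q(e)|\}.$$
This set is compact and invariant under rotations about $e$.

For $u\in\mathcal K$ there is $g\in L_2$ with $2\langle gu,e\rangle=q_0-q(u)-q(e)$. Then $gu+e$ lies in the interior of $\mathcal K$. By Step 1 and compactness, there is a finite set $F\subset\Gamma$ such that:

- $l(f)V^+$ is transverse to $V^0\oplus V^-$ for each $f\in F$;
- for each $u\in\mathcal K$, some $f\in F$ puts $\rho(f)u+e$ in a fixed compact subset of the interior of $\mathcal K$.

Let $\mathcal E_m$ be the family of affine subspaces $mu+y+Z$. Here $u\in\mathcal K$, the vector $y\in V^-$ has norm at most $1$, and $Z$ is the graph of a linear map $V^+\to V^0\oplus V^-$ of norm at most $1/m$.

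Given $E\in\mathcal E_m$, choose $f\in F$ for its vector $u$. The subspace $fE$ meets $V^0\oplus V^-$ in a point of norm $O(m)$. The $V^0$-component of this point is $m\rho(f)u+O(1)$, whichever of $V^0$ and $V^+\oplus V^-$ is invariant. Applying $\gamma^m$ adds $me$, rotates about $e$, and contracts the $V^-$-component and the slope exponentially. So for a fixed large $m$ we have $\gamma^mfE\in\mathcal E_m$, and $\gamma^mf$ expands distances on $E$ by a factor of at least $2$.

Iterating gives $\pi_j\in\Gamma$ and $E_j=\pi_jE_0\in\mathcal E_m$, where $\pi_j$ expands $E_0$ by a factor of at least $2^j$. Choose a bounded sequence $x_j\in E_j$. Then $\|\pi_j^{-1}x_j-\pi_{j-1}^{-1}x_{j-1}\|=O(2^{-j})$, so the sequence $\pi_j^{-1}x_j$ is bounded too. The $\pi_j$ form an infinite set, so the action is not properly discontinuous. ∎

## 5. Proof of Theorem B

Suppose that a crystallographic subgroup of $\mathrm{Aff}(\mathbb R^n)$, $n\le7$, is not virtually solvable. Let $(\Gamma,G,X)$ be its reduced action, so that $X=J\backslash\mathbb R^n$. Write $X$ in triangular form $V$. Let $L$ be the Levi subgroup; it acts faithfully on $V$. Let $Y$ be the symmetric space of $L$.

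### Four restrictions

1. *$L$ has a simple factor of real rank at least two.* This is [To, Theorem 1.2].

2. *$V$ is a reducible $L$-module.* Otherwise the triangular form has one step, the unipotent radical acts by translations, and Theorem A applies.

3. *$V\otimes\mathbb C$ has a zero weight for $L$.* Otherwise some nontrivial $\gamma\in\Gamma$ has $\bar\gamma$ without eigenvalue $1$. The triangular equations then give a fixed point of $\gamma$.

4. *$\dim V<\dim Y$.* Since $\Gamma$ acts properly and freely on $Y$, we have $\dim V=\operatorname{cd}\Gamma\le\dim Y$. Equality would make $\Gamma$ cocompact on $Y$. It would then contain an irreducible lattice of a group of real rank at least two. By Margulis [Ma, Ch. IX], every real linear representation of such a lattice has semisimple Zariski closure. That lattice would therefore fix a point of $X$.

### The possible modules

Write $V=W_1\oplus W_2$, where $W_1$ is irreducible and a factor of real rank at least two acts nontrivially on it. The classification of low-dimensional representations gives the following possibilities. Numbers in parentheses are dimensions of symmetric spaces.

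| $\dim W_1$ | Group acting on $W_1$ |
|---|---|
| 3 | $\mathrm{SL}_3(\mathbb R)$ (5) |
| 4 | $\mathrm{SL}_4(\mathbb R)$ (9), $\mathrm{Sp}_4(\mathbb R)$ (6) |
| 5 | $\mathrm{SL}_5(\mathbb R)$ (14), $\mathrm{SO}(3,2)$ (6) |
| 6 | $\mathrm{SL}_6(\mathbb R)$, $\mathrm{Sp}_6(\mathbb R)$, $\mathrm{SO}(3,3)$, $\mathrm{SO}(4,2)$, $\mathrm{SL}_3(\mathbb C)$, $\mathrm{SL}_3(\mathbb R)$ on $\mathrm{Sym}^2\mathbb R^3$, $\mathrm{SL}_3(\mathbb R)\times\mathrm{SL}_2(\mathbb R)$ on $\mathbb R^3\otimes\mathbb R^2$ |

Among these, only $\mathrm{SO}(3,2)$ has a zero weight. In that case restriction 4 forces $W_2$ to be the standard module of $\mathrm{SL}_2(\mathbb R)$.

In the other cases $W_2$ has a zero weight and dimension at most four. So it contains a trivial summand or a three-dimensional orthogonal summand. For $\dim W_1=3$, restriction 4 leaves only
$$W_2=\mathbb R,\quad\mathbb R^2\oplus\mathbb R,\quad\mathbb R^{2,1},\quad\mathbb R^3\oplus\mathbb R,$$
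where $\mathbb R^2$ is standard for $\mathrm{SL}_2(\mathbb R)$ and $\mathbb R^3$ is standard for a second factor $\mathrm{SL}_3(\mathbb R)$. For $\dim W_1=4$, the module $W_2$ is trivial, or $\mathbb R^2\oplus\mathbb R$, or three-dimensional orthogonal. For $\mathrm{SL}_5(\mathbb R)$ it is trivial.

So one of the following holds.

- **(I)** $V$ satisfies condition (i) of Lemma 6, and its zero weight space is a line.
- **(II)** $L$ is $\mathrm{SL}_4(\mathbb R)$ or $\mathrm{SL}_5(\mathbb R)$, the module $W_2$ is trivial, and $\dim V\ge6$.
- **(III)** $\dim W_1=6$ and $W_2=\mathbb R$.
- **(IV)** $L=L_1\times\mathrm{SO}(q)$ and $V=W_1\oplus\mathbb R^3$, as in Lemma 8.

### Excluding the four cases

**Case I.** Apply Lemma 6 to $[\Gamma,\Gamma]$.

**Case II.** As a module over the original Levi subgroup, $\mathbb R^n$ is the sum of $V$ and a module of dimension at most one. Corollary 7 applies to the original affine group.

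**Case III.** Here $X=\mathbb R^7$, and the action is the original affine one. Its linear part has composition factors $W_1$ and $\mathbb R$.

Suppose that $W_1$ is a submodule. Then the second derived subgroup of $\Gamma$ preserves every hyperplane parallel to $W_1$. Its Zariski closure contains $L$, so it has an element without eigenvalue $1$ on $W_1$. That element has a fixed point, which is impossible.

So there is an invariant line. Every element of $\Gamma$, and hence of $G$, has $1$ as an eigenvalue. A generic element has no such eigenvalue on $W_1$, so $G$ acts trivially on the line. The action therefore has the form in Theorem C(b), with $U=W_1$. The linear action on $W_1$ is irreducible, so its Zariski closure is reductive, with semisimple part $L$. The discreteness hypothesis holds because the action is reduced. After passing to a subgroup of finite index, this contradicts Theorem C.

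**Case IV.** We first check that the action on $X$ is affine. This is clear if $\dim X=n$. Otherwise $n=7$ and $\dim X=6$, so the $J$-orbits are connected curves. In that case $\mathbb R^7=W_1\oplus\mathbb R^3\oplus\mathbb R$ is a sum of pairwise non-isomorphic irreducible $L$-modules.

By complete reducibility, $\operatorname{Lie}J$ contains an $L$-invariant affine vector field that is nonzero at an $L$-fixed point. Its linear part is nilpotent and commutes with $L$, so it vanishes by Schur's lemma. Hence the $J$-orbits are parallel lines, and $G$ acts affinely on the quotient.

The projection $\rho(\Gamma)$ is Zariski dense in the simple group $\mathrm{SO}(q)$. After passing to a subgroup of finite index, it is therefore either dense in $\mathrm{SO}(q)^\circ$ or discrete.

If it is dense, Lemma 8 applies to $[\Gamma,\Gamma]$.

If it is discrete, the kernel of $\rho$ on $\Gamma$ is infinite, because $\operatorname{cd}\Gamma\ge6$. This kernel embeds in $G/R(G)$, and its Zariski closure is normal in $G$. So the Levi subgroup of that closure is $L_1$, and Corollary 7 applies to the kernel.

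Every case gives a contradiction, which proves Theorem B. ∎
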